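# Non-perturbative Large Deviations of a Hard Sphere Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** The large deviations of a hard sphere gas in the Boltzmann–Grad limit are expected to be governed by the action associated with a functional Hamilton–Jacobi equation. Cumulant expansions prove this for short times. We treat arbitrary times and deviations of arbitrary size, with no assumption on the solutions of the Boltzmann equation. Every path satisfying an integrability condition is followed by the deterministic gas with at least the predicted probability. The matching upper bound holds for all paths, on the event that few collisions have a very long causal history. In particular, every weak solution of the Boltzmann equation in this integrability class is a limit of hard sphere dynamics with suitably prepared, entropically chaotic data.

## 1 Introduction

Lanford [La] derived the Boltzmann equation from hard sphere dynamics for a fraction of the mean free time. Deng, Hani and Ma [DHM] extended the derivation to any interval on which the equation has a regular solution with Gaussian bounds. A central limit theorem on such intervals is given in [O1]. Unbounded initial data are treated, for short times, by Qi [Q2].

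Much less is known about atypical evolutions. Their cost was computed for stochastic models in [Le, Re, BBBO, He], and the same functional was conjectured for hard spheres by Rezakhanlou and by Bouchet [Bo]. Bodineau, Gallagher, Saint-Raymond and Simonella [BGSS] proved the conjecture for short times and regular paths, through the Hamilton–Jacobi equation for the cumulant generating functional. Qi [Q1] solved that equation globally near equilibrium, and left open its relation with the particle system at long times. A related question is raised in [BGSS, Section 1.4]: can one bias the initial measure efficiently so that the gas follows a prescribed path?

We construct such a bias, for any time horizon and for paths arbitrarily far from a Boltzmann solution. We also prove that it is optimal unless a positive proportion of the collisions have unboundedly long histories. No series expansion is used.

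Subsections 1.1 and 1.2 introduce the model and the action. The results are stated in Subsection 2.1, and Subsection 2.2 describes what remains open.

### 1.1 The Hard Sphere Gas and its Collision Flux

Fix $d\ge2$ and $T>0$, and let $\mu=\varepsilon^{1-d}$. We identify a point $z=(x,v)$ of $\mathbb D=\mathbb T^d\times\mathbb R^d$ with the *line* $z(t)=x+tv$. The total mass of a density $n$ is written $|n|$. We assume
$$f^0\in L^1(\mathbb D),\qquad C^{-1}e^{-C|v|^2}\le f^0\le C.\tag{H1}$$
Let $P$ be the law of a Poisson process $Z$ with intensity $\mu f^0$. The grand canonical measure $\mathbb P_\varepsilon$ is $P$ conditioned on the spheres of diameter $\varepsilon$ being disjoint. Each sphere must avoid a vanishing volume, so this condition has probability $e^{-o(\mu)}$. The spheres move freely and collide elastically.

Two lines $z,z_*$ have an *encounter* at time $t\in[0,T]$ if
$$z_*(t)=z(t)+\varepsilon\omega,\qquad |\omega|=1,\qquad B:=\big((v-v_*)\cdot\omega\big)_+>0 .$$
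Its outgoing lines $z',z'_*$ pass through $z(t),z_*(t)$ at time $t$, with velocities $v'=v-B\omega$ and $v'_*=v_*+B\omega$. We describe the encounter by $c=(z,t,v_*,\omega)$ and set
$$\sigma(dc)=B\,dz\,dt\,dv_*\,d\omega .$$
The parameter $c$ defines four lines also when $\varepsilon=0$, which is the convention in all limiting formulas. The measure $\sigma$ is invariant under the exchange $c\mapsto(z_*,t,v,-\omega)$ and under $c\mapsto(z',t,v'_*,-\omega)$.

Let $\pi_t^\varepsilon$ be the empirical measure, with mass $1/\mu$ per particle. Let $Q^\varepsilon=\mu^{-1}\sum\delta_c$, where the sum runs over both descriptions of every collision in $[0,T]$. We study $X^\varepsilon=(\pi_0^\varepsilon,Q^\varepsilon)$ in the weak topology of finite measures.

### 1.2 The Action

Let $q\in L^1(\sigma)$ be nonnegative and symmetric under exchange. Denote by $q^-(t,z)$ and $q^+(t,z)$ the densities of the images of $q\sigma$ by $(t,z)$ and by $(t,z')$. A *path* is a pair $(f,q)$ with $f\ge0$, $f(0)\in L^1$, and
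$$f^\sharp(t,z):=f(t,z(t),v)=f(0,z)+\int_0^t(q^+-q^-)(s,z)\,ds .$$
We identify it with $(f(0)dz,q\sigma)$. If $X^\varepsilon$ converges to a path, then $\pi^\varepsilon_t\to f(t)$ for every $t$.

With $h(a|b)=\int\big(a\log\frac ab-a+b\big)$, the *action* of a path is
$$\mathcal S(f,q)=h\big(f(0)\,|\,f^0\big)+\tfrac12\,h\big(q\,|\,ff_*\big).$$
The second integral is taken against $\sigma$, with $f=f^\sharp(t,z)$ and $f_*=f^\sharp(t,z_*)$. It vanishes exactly when $q=ff_*$. In that case $f$ solves the Boltzmann equation with integrable gain and loss terms, and we call it a *weak solution*.

## 2 Main Results

### 2.1 Large Deviations for Arbitrary Times

For the lower bound we assume
$$\begin{gathered}\int(1+|v|^2+|\log f(0)|)f(0)\,dz<\infty,\qquad \int(1+|v|^2+|\log q|+|\log f|)\,q\,d\sigma<\infty,\\ \int_0^T\!\!\int\Big(\int(1+|v|)f\,dv\Big)^2dx\,dt<\infty .\end{gathered}\tag{H2}$$
No smallness, continuity, boundedness or Gaussian decay is required. For example, (H2) holds if $f\le C(1+|v|)^{-d-4}$ and $q=ff_*e^{b}$ with $b$ bounded.

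The *depth* of a collision is the length of the longest chronological sequence of collisions ending with it in which consecutive collisions share a particle. It is the height of the backward cluster of [APST]. For a nonnegative sequence $\theta=(\theta_k)_{k\ge0}$ tending to zero, however slowly, put
$$\mathcal A_\theta=\{\text{for every }k,\text{ at most }\theta_k\mu\text{ collisions have depth greater than }k\}.$$
This event allows the collision graph to have a giant component.

**Theorem 2.1 [Lower Bound].** *Assume (H1). Let $(f,q)$ be a path satisfying (H2), and let $\mathcal O$ be an open neighbourhood of it. For every $\delta>0$ there is $\theta$ such that*
$$\liminf_{\varepsilon\to0}\mu^{-1}\log\mathbb P_\varepsilon(X^\varepsilon\in\mathcal O,\ \mathcal A_\theta)\ge-\mathcal S(f,q)-\delta .$$
*In particular, $\liminf\mu^{-1}\log\mathbb P_\varepsilon(X^\varepsilon\in\mathcal O)\ge-\mathcal S(f,q)$.*

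**Theorem 2.2 [Upper Bound].** *Assume (H1). Let $\mathcal F$ be closed and let $\theta$ be arbitrary. If*
$$\limsup_{\varepsilon\to0}\mu^{-1}\log\mathbb P_\varepsilon(X^\varepsilon\in\mathcal F,\ \mathcal A_\theta)=-S>-\infty,$$
*then $\mathcal F$ contains a path with $\mathcal S(f,q)\le S$.*

**Corollary 2.3 [Kinetic Limit for Weak Solutions].**

(a) *For every path satisfying (H2), there are initial laws $\widetilde{\mathbb P}_\varepsilon$ under which $X^\varepsilon\to(f,q)$ and whose relative entropy satisfies $\limsup\mu^{-1}H(\widetilde{\mathbb P}_\varepsilon|\mathbb P_\varepsilon)\le\mathcal S(f,q)$. If $f$ is a weak solution, then $\mu^{-1}H(\widetilde{\mathbb P}_\varepsilon|\mathbb P_\varepsilon)\to h(f(0)|f^0)$. Thus the data are entropically chaotic in the sense of [CCLLV].*

(b) *Let $\mathcal U$ be an open set containing all weak solutions on $[0,T]$ with datum $f^0$. For every $\theta$ there is $c>0$ such that $\mathbb P_\varepsilon(X^\varepsilon\notin\mathcal U,\ \mathcal A_\theta)\le e^{-c\mu}$ for small $\varepsilon$.*

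*Proof.* For (a), condition $\mathbb P_\varepsilon$ on slowly shrinking neighbourhoods of the path. The bound $\liminf\mu^{-1}H\ge h(f(0)|f^0)$ follows from $\pi_0^\varepsilon\to f(0)$ and the entropy inequality. For (b), the complement of $\mathcal U$ contains no path of zero action. ∎

Let $g$ be a $C^1$ function such that $g$ and $D_tg=(\partial_t+v\cdot\nabla_x)g$ are bounded. The cumulant generating functional of [BGSS, Q1] is
$$\mathcal I^\varepsilon(T,g)=\mu^{-1}\log\mathbb E_\varepsilon e^{\mu G},\qquad G=\pi^\varepsilon_T(g(T))-\int_0^T\pi_t^\varepsilon(D_tg)\,dt .$$
Integrating along the trajectories gives
$$G=\pi_0^\varepsilon(g(0))+\int\big[g(t,z(t),v')-g(t,z(t),v)\big]\,Q^\varepsilon(dc),$$
which is a continuous function of $X^\varepsilon$. Let $\mathcal I^\varepsilon_\theta\le\mathcal I^\varepsilon$ be obtained by restricting the expectation to $\mathcal A_\theta$. Since $\mu|G|\le C\,\#Z$, Varadhan's lemma gives the following.

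**Corollary 2.4 [Cumulant Generating Functional].** *For all $T$ and all such $g$,*
$$\sup_{\rm(H2)}(G-\mathcal S)\le\sup_\theta\liminf_{\varepsilon\to0}\mathcal I_\theta^\varepsilon\le\sup_\theta\limsup_{\varepsilon\to0}\mathcal I^\varepsilon_\theta\le\sup_{\rm all\ paths}(G-\mathcal S).$$

The supremum of $G-\mathcal S$ is the variational formula for the Hamilton–Jacobi equation. Its formal Euler–Lagrange equations are the coupled Boltzmann equations of [Q1].

*Idea of the proof.* We insert the particles one at a time, in random order. A new particle collides with free flights that are already present, and the outgoing particles do the same. Every collision is then charged to the last of its ancestors to be inserted, whose initial position is still random. Sections 3 and 4 show that the new particle sees a Poisson environment, even on events of exponentially small probability. Section 5 adds up the costs of the insertions. Sections 6 and 7 prove the two bounds.

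Exposure in random order comes from the entropy method of Radhakrishnan [Ra]. A random greedy construction followed by a completion step is a standard way to count combinatorial structures, see [Ke]. The cost (5.3) is a Bethe entropy of the kind found in [BC], and the compactness in Section 4 is the dual form of velocity averaging [GLPS].

### 2.2 Future Directions

**Deep collisions.** We do not prove the upper bound without $\mathcal A_\theta$. Consequently we obtain only a lower bound for the unrestricted functional $\mathcal I^\varepsilon$. Corollary 2.3 does not contain the theorem of [DHM] either: the data in (a) are prepared, and (b) does not assert that $\mathcal A_\theta$ is typical.

**Non-uniqueness.** Suppose two weak solutions satisfying (H2) have the same datum. Mixing the two laws from Corollary 2.3(a) then gives entropically chaotic data for which chaos does not propagate. The solutions of [O2] are natural candidates, but we have not checked (H2) for them.

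## 3 Diagrams and Networks

All diagrams below have boundedly many encounters and bounded speeds. Constants may depend on these bounds and on $d,T,f^0$, but not on $\varepsilon$.

We use Mecke's theorem [LP, Theorems 4.1 and 4.4]. A point process $N$ is Poisson with finite intensity $\Lambda$ if and only if
$$E\sum_{c\in N}\psi(c)F(N-\delta_c)=\Lambda(\psi)\,EF(N)$$
for all bounded $\psi,F$. The analogous formula then holds for sums over distinct tuples.

### 3.1 Tree Diagrams

The usual change of variables gives, for fixed $z$,
$$\mu\int dz_*\sum_{c\text{ encounter of }z,z_*}\Phi(c)=\int\Phi(c)\,B\,dt\,dv_*\,d\omega.\tag{3.1}$$

A *diagram* consists of finitely many lines, called its particles, and a list of distinct encounters. The incoming lines of each encounter are particles or outgoing lines of encounters listed earlier. A line may be used several times, and the list need not be chronological. Join each encounter to its four lines. If the resulting graph is a tree, we speak of a *tree diagram*.

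On tree diagrams of a given shape with $k$ particles, let $\mathfrak m$ be the measure $\mu^{k-1}dz_1\cdots dz_k$, counted with multiplicity. For any line $r$ of the shape,
$$\mathfrak m=dr\prod_{\rm encounters}B\,dt\,dv\,d\omega.\tag{3.2}$$
Here each encounter is parametrized from its line nearest to $r$, with time reversed if that line is outgoing. To prove (3.2), delete the last encounter, root the two remaining trees at its incoming lines, and use induction, (3.1) and the symmetries of $\sigma$. Thus $\mathfrak m$ is finite and independent of $\varepsilon$ in these parameters, and every line has a bounded density under $\mathfrak m$.

Lift a tree diagram to $\mathbb R^d$. It has a *recollision* if two of its lines come within distance $\varepsilon$ on the torus during $[0,T]$. We disregard the case where the two lines belong to a common encounter and their lifts are within distance $\varepsilon$.

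After an encounter, the lift of an outgoing line does not approach the lifts of the other three lines. Hence an additional encounter between two lines of a tree diagram, later than both their births, is a recollision.

**Lemma 3.1 [Recollisions].** *The $\mathfrak m$-measure of the tree diagrams with a recollision tends to zero.*

*Proof.* Take $\varepsilon=0$. Let $r_0,\dots,r_k$ be a path of lines in the tree, with $r_{i-1}$ and $r_i$ meeting at time $t_i$. Given $r_0,\dots,r_{k-1}$ and $t_k$, the velocity of $r_k$ has an absolutely continuous law, by (3.2). The velocities for which $r_k$ meets $r_0$ at a time other than $t_k$ lie on countably many straight lines, so they form a null set. By induction, $r_k(t_k)\ne r_0(t_k)$ almost surely when $k\ge2$.

So in almost every diagram the lines meet only at their common encounters. Such a diagram has no recollision for small $\varepsilon$, and dominated convergence concludes. ∎

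**Lemma 3.2 [Rare Diagrams].** *For all $C_0,\delta>0$ there is $\eta>0$ with the following property. If $\mathfrak m(\mathcal N)\le\eta$, then outside an event of $P$-probability $e^{-C_0\mu}$, some set of at most $\delta\mu$ particles meets every diagram of $\mathcal N$ built on $Z$.*

*Proof.* The expected number of families of $k$ disjoint diagrams of $\mathcal N$ is at most $(C\eta\mu)^k/k!$. Take $k$ to be a small multiple of $\delta\mu$, and use the particles of a maximal disjoint family. ∎

The same argument shows that $o(\mu)$ particles meet all initially overlapping pairs of bounded speed.

### 3.2 Networks

Fix $L$, $V$ and a finite set of marks. A *network* $R$ on $Z$ is a diagram on particles of $Z$ with speed at most $V$. Its lines are called *rays*, and each carries a mark. We require two properties.

* Each ray is incoming in at most one encounter, which is later than its birth. A ray incoming in no encounter is *open*.
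* The *history* of each ray, meaning the subdiagram needed to produce it, is a tree diagram on at most $L$ particles. These particles are its *ancestors*.

Two rays are *related* if they have a common ancestor. A particle is an ancestor of fewer than $2^L$ rays, so a ray has fewer than $L2^L$ relatives. For $Y\subset Z$, let $R^Y$ consist of the rays whose ancestors all lie in $Y$. To *remove* $Y$ is to pass to $R^{Z\setminus Y}$.

**Lemma 3.3 [Decoupling].** *Fix a rule that assigns a set $D(R')\subset\mathbb D$ to every network $R'$. For all $C_0,\delta>0$ there is $\eta>0$, independent of the rule, such that the following holds outside an event of probability $e^{-C_0\mu}$. For every network $R$ on $Z$ and every $Y\subset Z$ for which $D(R^{Z\setminus Y})$ has volume at most $\eta$, at most $\delta\mu$ rays of $R^Y$ lie in $D(R^{Z\setminus Y})$.*

*Proof.* The expected number of families of disjoint marked histories is at most $e^{C\mu}$. The histories of a network can be split into $L2^L$ such families. Hence the number $M(Z)$ of networks is at most $e^{C_1\mu}$, outside an event of probability $\frac12e^{-C_0\mu}$.

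A violation produces $k=\lceil\delta\mu/(L2^L)\rceil$ disjoint histories ending in $D(R')$, where $R'$ is a network on the other particles. The function $M$ is increasing in $Z$. By Mecke's formula and (3.2), the expected number of such configurations on $\{M(Z)\le e^{C_1\mu}\}$ is at most $e^{C_1\mu}(C\eta\mu)^k/k!$. It remains to take $\eta$ small. ∎

Given $p\in(0,1)$ and a ray $e$, let $R_e$ be the random network obtained by removing the ancestors of $e$, and removing every other particle independently with probability $p$. Averaging Lemma 3.3 over a random set $Y$ gives
$$\sum_{e\in R}\mathrm{Prob}\big(e\in D(R_e),\ \mathrm{vol}\,D(R_e)\le\eta\big)\le p^{-L}\delta\mu.\tag{3.3}$$

**Typical sequences.** We apply these lemmas, and one more estimate in Section 4, to countably many choices of the data. We also require $\#Z\le C\mu$ and tightness of the empirical velocities, which follow from Poisson tail bounds.

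Fix $C_0$, and impose at each $\varepsilon$ a slowly growing finite number of these conditions. This gives events $\mathcal G_\varepsilon$ with $P(\mathcal G_\varepsilon^c)\le e^{-C_0\mu}$. Every condition holds eventually along any sequence $Z_\varepsilon\in\mathcal G_\varepsilon$. We call such a sequence *typical*.

Along a typical sequence, every limit of the empirical measure of the rays or encounters of a network is absolutely continuous. Indeed, a compact null set is covered by a finite union of basic open sets of small measure, to which Lemma 3.2 applies.

Suppose the rays have limit density $n$, and let $\mathbb K\subset\mathbb D$ be compact. To *trim* the network to $\mathbb K$, remove one ancestor of each ray outside a slowly shrinking neighbourhood of $\mathbb K$. This removes at most $\mu(\int_{\mathbb K^c}n+o(1))$ particles. Any new limit density is at most $n\mathbf 1_{\mathbb K}$.

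## 4 The Environment of a Test Particle

### 4.1 Regular Chains

A *chain* starts from a line $z_0$. It makes $m$ encounters, at times $t_1<\dots<t_m$, with *partners* $e_1,\dots,e_m$. After each encounter it follows a specified outgoing line, and it ends with a line $r$. For $t>t_m$ put
$$\Theta_\varepsilon\big(z_0,(t_i,v_i,\omega_i)_{i\le m},t\big)=\big(e_1,\dots,e_m,t,r(t)\big).$$
Call (chain, $t$) *regular* if $\Theta_0$ is a submersion at that point.

Almost every point is regular. This is clear for $m=0$. If it holds for $m-1$, then the parameters other than $(\omega_m,t)$ map submersively to $(e_1,\dots,e_m,t_m)$ almost everywhere. Choose a tangent vector $\xi$ that fixes the $e_i$ and satisfies $\xi t_m=1$. Let $u$ be the incoming relative velocity at time $t_m$. For either outgoing line,
$$r(t)-e_m(t)=(t-t_m)(u\cdot\hat n)\,\hat n,$$
where the unit vector $\hat n$ can replace $\omega_m$ as a local coordinate almost everywhere. At fixed $(\hat n,t)$, the $\xi$-derivative of the length is $-u\cdot\hat n+(t-t_m)\,\xi u\cdot\hat n$. It vanishes for at most one $t$. Polar coordinates complete the induction.

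A *cutoff* $\mathcal K$ assigns to each chain shape with $1\le m\le L$ an open set with null boundary, whose closure is a compact set of regular points. For $m=0$ it imposes only a speed bound. We fix a sequence of cutoffs exhausting the regular points. From now on $z_0$ is random, with a fixed bounded density and bounded speed.

**Lemma 4.1.** *Let $e_1,\dots,e_m,e$ be arbitrary lines of bounded speed, and consider the chains with partners $e_1,\dots,e_m$.*

(a) *For $\Phi\ge0$, we have $E\sum_{\rm chains}\int\mathbf 1_{\mathcal K}\,\Phi(t,r(t))\,dt\le C_{\mathcal K}\,\mu^{-m}\|\Phi\|_{L^1}$.*

(b) *The expected number of encounters of their last lines with $e$, at times allowed by $\mathcal K$, is at most $C_{\mathcal K}\,\mu^{-m-1}$.*

*Proof.* We have $\Theta_\varepsilon\to\Theta_0$ in $C^1$. So the image by $\Theta_\varepsilon$ of Lebesgue measure on $\mathcal K$ has a uniformly bounded density. By (3.1), this proves (a) for almost every $(e_1,\dots,e_m)$. For continuous $\Phi$ the left side is lower semicontinuous in the $e_i$, because encounters are transversal. The bound therefore holds everywhere.

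After an encounter, $r$ stays within $2\varepsilon$ of $e$ for a time $c\varepsilon$. Part (b) follows from (a), with a slightly larger cutoff and $\Phi=(c\varepsilon)^{-1}\mathbf 1_{|x-e(t)|\le2\varepsilon}$. ∎

### 4.2 The Poisson Limit

Given a network $R$, define the *test tree* $\mathcal T(R)$ as follows. The line $z_0$ has generation $0$. For each line of generation at most $L$, record all its encounters with rays of $R$ that are later than its birth and allowed by $\mathcal K$, together with the marks of the partners. The outgoing lines of these encounters form the next generation. The network itself is not modified.

The *Poisson tree* with densities $(n_a)$ is built in the same way at $\varepsilon=0$. Each of its lines carries an independent Poisson process of encounters, with intensity $\mathbf 1_{\mathcal K}\,n_a(z_*)B\,dt\,dv_*\,d\omega$ for the mark $a$.

**Proposition 4.2 [Poisson Environment].** *Let $R=R_\varepsilon$ be any networks on a typical sequence, and suppose that the rays of mark $a$ have limit density $n_a$. Then $\mathcal T(R)$ converges in law to the Poisson tree. With probability tending to one, no two of its encounters have related partners.*

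*The same holds for the encounters of generation $0$ when $z_0$ is replaced by all the lines of a random tree diagram having a fixed bounded density with respect to $\mathfrak m$.*

*Proof.* **Step 1: related partners.** Suppose that some network on $Z$ produces two related partners with probability at least $\delta$. In that case the two chains and the histories of their partners contain a cycle. List the histories first. The first encounter that closes a cycle is a recollision of a tree diagram. This is also true when a partner is met before its birth, since no partner descends from $z_0$.

Add an independent Poisson process of test particles, with intensity $\mu$ times the law of $z_0$, and examine them in turn. Suppose the diagrams already found use at most $\delta'\mu$ particles. By Lemma 4.1(b), the next tree avoids these particles with probability at least $1-C\delta'$. For small $\delta'$ we thus find, with probability at least $1/2$, at least $c\mu$ disjoint tree diagrams with a recollision.

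By Lemma 3.1 and the first moment bound in Lemma 3.2, the set of such $Z$ has superexponentially small probability. We exclude it from $\mathcal G_\varepsilon$. The same argument applies to a Poisson process of test diagrams.

**Step 2: an averaging identity.** Refine the marks so that they determine the number of ancestors, passing to a subsequence if necessary. Fix a generation $m$ and a mark $a$ with $k$ ancestors. Let $\psi$ be a continuous function of an encounter and of the chain leading to it. Let $\phi(r,\mathcal T)\in[0,1]$ be measurable. Both are taken from countable families. For a subnetwork $R'$ and a line $e$ of bounded speed, put
$$\Psi_{R'}(e)=\mu\,E\sum_r\phi(r,\mathcal T(R'))\sum_c\psi(c).$$
Here $r$ runs over generation $m$ of $\mathcal T(R')$, and $c$ runs over the allowed encounters of $r$ with $e$. By Lemma 4.1(b), these functions are uniformly bounded.

They also form a relatively compact set in $L^1$. Indeed, approximate $\psi B$ uniformly by sums of products $\psi_1(r,t)\psi_2(v_*)\psi_3(\omega)$. By (3.1) and Lemma 4.1(a), the resulting error is small in $L^\infty$, and each product contributes a function
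$$(y,v_*)\mapsto\psi_2(v_*)\int_0^T\rho(t,y+tv_*)\,dt$$
with $\rho$ uniformly bounded. This operator on $\rho$ is compact from $L^2$ to $L^2_{\rm loc}$. On the spatial Fourier mode $j$ it is Hilbert–Schmidt, and its norm is $O(|j|^{-1/2})$ by Plancherel's theorem in $t$.

Choose a finite $\eta^2$-net of uniformly bounded continuous functions $\Psi_i$. Let $D(R')$ be the set where $\Psi_{R'}$ differs by more than $\eta$ from a nearest $\Psi_i$. Its volume is at most $\eta$.

Let $Y$ contain each particle independently with probability $p$, and put $R^\circ=R^{Z\setminus Y}$. Each ray has boundedly many relatives, so the rays of $R^Y$ with mark $a$ have limit density $p^kn_a$, in probability. Test this against the $\Psi_i$, apply Lemma 3.3, and let $\eta\to0$. We obtain, in mean,
$$\mu^{-1}\sum_{e\in R^Y\text{ of mark }a}\Psi_{R^\circ}(e)-p^k\int\Psi_{R^\circ}\,n_a\longrightarrow0 .$$
Take the expectation, divide by $p^k$ and use (3.1):
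$$\sum_{e\in R\text{ of mark }a}E\sum_r\phi(r,\mathcal T(R_e))\sum_c\psi(c)=E\sum_r\phi(r,\mathcal T(R^\circ))\,\Lambda(r)+o(1),\tag{4.1}$$
where
$$\Lambda(r)=\int\mathbf 1_{\mathcal K}\,\psi\,n_a(z_*)\,B\,dt\,dv_*\,d\omega .$$
By Lemma 4.1(a), replacing $n_a$ by a continuous function $\tilde n$ changes $\Lambda$ to a bounded function $\tilde\Lambda$ with $E\sum_r|\Lambda-\tilde\Lambda|\le C\|n_a-\tilde n\|_{L^1}$. The same bound holds in the Poisson tree.

**Step 3: uniform integrability.** Let $N(r)$ be the number of encounters of $r$, and let $N_m$ be the sum of $N(r)$ over generation $m$. Lemma 4.1(b) gives $EN_m\le C$. It also shows that the encounters whose partner is related to an earlier partner of the same chain have expected number $O(1/\mu)$.

Consider any other encounter, between $r$ and $e$, and suppose that $N(r)\ge A$ with $A$ large. Take $p=1/2$. With probability at least $c>0$, the line $r$ remains in $\mathcal T(R_e)$ and keeps at least $cA$ encounters. Apply (4.1) with $\psi=1$ and $\phi=\mathbf 1_{N(r)\ge cA}$, and sum over the marks. This gives
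$$\limsup E\sum_rN(r)\mathbf 1_{N(r)\ge A}\le C\limsup E\sum_r\mathbf 1_{N(r)\ge cA}\,\Lambda(r).$$
The expected number of lines counted on the right is $O(1/A)$. Replacing $\Lambda$ by $\tilde\Lambda$ shows that the right side tends to zero as $A\to\infty$. Generation $m\ge1$ has $2N_{m-1}$ lines, so every $N_m$ is uniformly integrable, by induction.

**Step 4: identification.** Let $\phi=F$ be a continuous function of $z_0$ and of the encounters of generations at most $m$. Suppose $\mathcal T(R)$ has at most $A$ encounters and no related partners. Let $c$ be an encounter of generation $m$, with partner $e$. Up to generation $m$, each of the identities
$$\mathcal T(R_e)=\mathcal T(R)-\delta_c,\qquad \mathcal T(R^\circ)=\mathcal T(R)$$
holds with probability at least $1-LAp$.

In (4.1), let $\varepsilon\to0$, then $p\to0$, then $A\to\infty$. By Steps 1 and 3, every limit law satisfies
$$E\sum_c\psi(c)F(\mathcal T-\delta_c)=E\Big[F(\mathcal T)\sum_r\Lambda(r)\Big].$$
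By Mecke's theorem, the encounters of generation $m$ are conditionally Poisson given the earlier generations. Induction on $m$ completes the proof. ∎

## 5 Cascades and their Cost

Attach to each mark $a$ an interval $J_a\subset[0,T]$, possibly empty. A ray must avoid unplanned encounters during the interval of its mark. We write $J_r$ for the interval of a ray $r$.

**Definition 5.1 [Cascade].** A *cascade* $\gamma$ starts from a marked line, its root. Each of its rays is either left open or makes one encounter, after its birth, with an outside marked line called the *target*. The two outgoing lines are new marked rays of $\gamma$. We allow at most $L$ generations and bounded speeds. The measure $d\gamma$ is $dz\prod B\,dt\,dv_*\,d\omega$, summed over shapes and marks.

A cascade with root $z_0$ is *admissible* for a network $R$ if:

1. its encounters belong to $\mathcal T(R)$ and its targets are open;
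2. no ray $r$ of $\gamma$ has a further encounter in $\mathcal T(R)$ with a ray $e$ at a time in $J_r\cap J_e$;
3. adding $\gamma$ to $R$ gives a network.

Suppose the rays of mark $a$ have density $n_a$, and the open ones have density $o_a$. Count the cascades satisfying conditions 1 and 2 in the Poisson tree without cutoff, and integrate the root against $f^0$. By Mecke's formula, their mean measure is
$$\beta(d\gamma)=f^0(z_0)\prod_{\rm targets}o_b(z_*)\prod_{r\in\gamma}e^{-\nu(r)}\,d\gamma,\qquad \nu(r)=\sum_b\int_{t\in J_r\cap J_b}n_b(z_*)\,B\,dt\,dv_*\,d\omega.\tag{5.1}$$
In $\nu(r)$ the time $t$ is later than the birth of $r$. We write $\beta_{\mathcal K}$ for the version with cutoff.

A measure $\alpha$ on cascades determines $n$, as the density of its rays. It determines $o$, as the density of its open rays minus that of its targets. We then write $\beta[\alpha]$.

**Definition 5.2 [Profile].** Divide the marks into *colliding* and *final* ones. A *profile* consists of initial densities $n_a^0$ and of exchange-symmetric densities $q_{ab}^{a'b'}\in L^1(\sigma)$. The latter describe encounters with colliding incoming marks $a,b$ and outgoing marks $a',b'$. We assume that the marks are graded, and that outgoing marks have higher grade than incoming ones.

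For a family $\chi=(\chi_{ab}^{a'b'})$, let $\mathrm{In}_a\chi$ be the density of the first incoming line when its mark is $a$, all other marks being summed. Define $\mathrm{Out}_a\chi$ in the same way from the first outgoing line. We require that
$$n_a:=n_a^0+\mathrm{Out}_a\,q$$
be bounded with bounded support, and that $n_a=\mathrm{In}_a\,q$ for colliding $a$.

For $s\in[0,1]$, define $u_a(s,z)$ by induction on the grade, and then $\bar u_a(s,z)$, through
$$n_au_a=s\,n_a^0+\mathrm{Out}_a(q\,uu_*),\qquad n_a\bar u_a=\mathrm{In}_a(q\,u_*).$$
Here $u$ and $u_*$ are evaluated on the two marked incoming lines. If the particles carry independent uniform labels, $u$ is the probability that all ancestors of a ray have labels below $s$, and $\bar u$ is the same probability for its partner. Both are nondecreasing polynomials in $s$, bounded by $s$. Moreover $u(1)=1$, and $\bar u(1)=1$ for colliding marks.

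Let $\beta_s$ be (5.1) with ray densities $n_au_a$ and open densities $n_au_a(1-\bar u_a)$. Put $\alpha_s=w\beta_s$, where
$$w(s,\gamma)=\frac{n_a^0}{f^0}(z_0)\prod_{\rm encounters}\frac{q_{ab}^{a'b'}(c)}{n_a(z)\,n_b(z_*)\,(1-\bar u_b(z_*))}\ \prod_{\rm open\ rays}(1-\bar u)\ \prod_{r\in\gamma}e^{\nu(r)}.\tag{5.2}$$
We set $w=0$ where a denominator vanishes. With $f^J(t,z)=\sum_a\mathbf 1_{J_a}(t)\,n_a(z)$, the *cost* of the profile is
$$\mathcal E=|f^0|+\sum_a\int n_a^0\Big(\log\frac{n_a^0}{f^0}-1\Big)+\frac12\sum\int q_{ab}^{a'b'}\Big(\log\frac{q_{ab}^{a'b'}}{n_a(z)n_b(z_*)}+1\Big)d\sigma+\frac12\int f^Jf^J_*\,d\sigma.\tag{5.3}$$

**Lemma 5.3 [Summing the Insertions].** *Under $\alpha_s$, the roots, rays, open rays and encounters have respective densities*
$$n_a^0,\qquad n_a\,\partial_su_a,\qquad n_a(1-\bar u_a)\,\partial_su_a,\qquad q\,u_*\,\partial_su.\tag{5.4}$$
*We have $\beta_s=\beta[\int_0^s\alpha_{s'}\,ds']$ and*
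$$\int_0^1\!\!\int\log w\,d\alpha_s\,ds-\sum_a|n_a^0|+|f^0|\le\mathcal E.\tag{5.5}$$
*If every ray is born before its interval begins, then (5.5) is an equality. In that case it holds for any family of measures with the marginals (5.4).*

*Proof.* The measure $\alpha_s$ describes a branching process started from the densities $n_a^0$. A ray stays open with probability $1-\bar u$. Otherwise it makes an encounter, with density $qu_*/n$. By exchange symmetry, the ray density $n\rho$ satisfies
$$n_a\rho_a=n_a^0+\mathrm{Out}_a\big(q(\rho u_*+u\rho_*)\big).$$
Hence $\rho=\partial_su$, which gives (5.4). The targets have density $nu\,\partial_s\bar u$. So the open density changes at the rate $\partial_s[nu(1-\bar u)]$, as required.

Now integrate the logarithm of (5.2). Since $\int_0^1\partial_s(uu_*)\,ds=1$, the factors $q/(n_an_b)$ give the logarithmic term of (5.3). For the same reason the terms $\nu(r)$ give at most $\frac12\int f^Jf_*^J\,d\sigma$, with equality in the stated case. For a colliding mark, the factors $1-\bar u$ give $n_a$ times
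$$\int_0^1\log(1-\bar u)\;\partial_s[u(1-\bar u)]\,ds=\int_0^1u\,\partial_s\bar u\,ds .$$
Summed over all rays, this is the total mass of the targets, which equals $\frac12\sum\int q_{ab}^{a'b'}d\sigma$. ∎

## 6 Proof of the Upper Bound

Take $C_0=S+1$. Along a subsequence there are events
$$E_\varepsilon\subset\{X^\varepsilon\in\mathcal F\}\cap\mathcal A_\theta\cap\mathcal G_\varepsilon,\qquad P(E_\varepsilon)\ge e^{-\mu(S+o(1))}.$$
Any tight statistic can be made to converge uniformly on $E_\varepsilon$. To do so, cover its range by finitely many small balls, keep the most likely one, and refine slowly along a subsequence. This preserves the bound on $P(E_\varepsilon)$, and we do it without further comment.

**Step 1: extracting a network.** Consider the free flights whose history has depth at most $k$, is a tree, and involves only particles of initial speed at most $V$. Their lines form a network with $L=2^k$.

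A particle is an ancestor of at most $2^k$ collisions of depth at most $k$. By the definition of $\mathcal A_\theta$ and Lemmas 3.1 and 3.2, the omitted flights have arbitrarily small mass when $k$, and then $V$, is large. Therefore $X^\varepsilon$ is tight and its limit is absolutely continuous. This limit is a path $(f,q)\in\mathcal F$.

Trim the network to a large compact set on which $f(0)+\int_0^Tq^+dt$ is bounded. We get a network $R$ with bounded limit density. The limit mass $\zeta$ of the flights outside $R$ is as small as we wish.

Cut $[0,T]$ into windows $(t_{j-1},t_j]$ of length $\tau$. Mark each ray by $a=(a^-,a^+)$ as follows.

* The past $a^-=(k,i)$ gives its number of ancestors and its birth window, with $i=1$ for initial rays.
* If its flight lasts until $T$, then $a^+=\infty$ and $J_a=(t_i,T)$.
* If it ends in an encounter of $R$ in window $j$, with a partner that has $k'$ ancestors, then $a^+=(j,k')$ and $J_a=(t_i,t_{j-1})$.
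* Otherwise $a^+=\dagger$ and $J_a=\emptyset$. These rays have mass at most $\zeta$.

The limit densities form a profile, graded by $k$, in which $\infty$ and $\dagger$ are final. For this profile $u_a=s^k$, and $\bar u_a=s^{k'}$ for colliding marks.

**Step 2: the cost is paid.** We claim that for every $\kappa\in(0,1/2)$,
$$\mathcal E\le S+\kappa|f^0|+\zeta\log(1/\kappa).\tag{6.1}$$

Give the particles independent uniform labels in $[0,1]$, and give each ray the largest label among its ancestors. The rays with a given label form a cascade, and $R$ is built by inserting these cascades in order. Each ray has boundedly many relatives, so the law of large numbers applies to the labels. The limit $\alpha(ds,d\gamma)$ of the empirical measure of labelled cascades therefore has the marginals (5.4).

Fix $\delta>0$. For a large cutoff $\mathcal K$, Lemma 3.2 lets us remove $\delta\mu$ particles so that every remaining cascade lies in its test tree. These cascades are admissible, because each $J_r$ lies inside a true free flight.

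Call a particle *crowded* if its test tree in the network of the other particles has more than $A$ encounters. Then some line of the tree has at least $cA^{1/(L+1)}$ encounters. Remove each particle with probability $1/2$. With probability bounded below, this line survives together with a fixed fraction of its encounters. On the other hand, in any fixed network the roots with such a large tree form a set of small volume, by Lemma 4.1(b). So (3.3) shows that at most $\delta\mu$ particles are crowded when $A$ is large. Remove these as well, and call the new limit $\alpha'$. Then $\|\alpha'-\alpha\|_{TV}\le C_L\delta$.

Let $\phi(s,\gamma)$ be bounded and continuous. Run through an arbitrary labelled configuration in the order of the labels. At each particle make one of two kinds of choice:

* ignore the particle, with weight $\kappa$;
* if its current test tree has at most $A$ encounters, insert an admissible cascade, with weight $e^\phi$.

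Let $b_s$ be the total weight of the choices for a new particle at label $s$, integrated against $f^0$. It is bounded. Put
$$W=\sum_{\rm sequences\ of\ choices}\Big(\prod{\rm weights}\Big)\exp\Big(\mu|f^0|-\mu\int_0^1b_s\,ds\Big).$$
Then $EW=1$, because $EW$ is the total mass of the law of the jump process with these rates.

On $E_\varepsilon$, keep only the term that corresponds to our network. Proposition 4.2 gives
$$\limsup b_s\le\kappa|f^0|+\beta_{\mathcal K}[\alpha'_{\le s}](e^\phi),$$
where $\alpha'_{\le s}$ is the part with labels at most $s$. Markov's inequality then yields
$$\int\phi\,d\alpha'-\int_0^1\beta_{\mathcal K}[\alpha'_{\le s}](e^\phi)\,ds+|f^0|\le S+\kappa|f^0|+(\zeta+2\delta)\log(1/\kappa).$$

Let $\delta\to0$ and let $\mathcal K$ exhaust the regular points. All ray densities stay bounded, so we may replace $\alpha'$ by $\alpha$ and $\beta_{\mathcal K}[\alpha'_{\le s}]$ by $\beta_s$. The inequality extends to bounded measurable $\phi$. It then extends to $\phi=\log w$ by truncation, since the negative part of $\log w$ is $\alpha$-integrable by (5.4). We have $\beta_s(w)=\sum_a|n_a^0|$, so the equality case of Lemma 5.3 gives (6.1).

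**Step 3: forgetting the marks.** Let $n^0$ and $\tilde q$ be the sums over all marks. Among the rays with $a^+\ne\dagger$, define the following densities:

* $\tilde f^\sharp(t,z)$, for the rays in flight at time $t$;
* $F_j(z)$, for the rays in flight at some time of window $j$;
* $l_j(z)$, for the rays colliding in window $j$;
* $l_{j,a^-}(z)$, for the part of $l_j$ with past $a^-$.

Put $\lambda_j=l_j/F_j$. Given $z$ and $a^-=(k,i)$, assign to the futures $\dagger$, $(j,k')$ and $\infty$ the respective weights
$$\kappa,\qquad(1-\kappa)\,\frac{n_a}{l_{j,a^-}}\,\lambda_j\prod_{i\le i'<j}(1-\lambda_{i'}),\qquad(1-\kappa)\prod_{i'\ge i}(1-\lambda_{i'}).$$
These weights have sum at most one.

In (5.3), compare the conditional law of the futures of newborn rays with these weights, using the positivity of relative entropy. The factors $n_a/l_{j,a^-}$ replace $n_an_b$ by $l_{j,a^-}l_{j,b^-}$. The log-sum inequality then removes the pasts, and leaves the collision term
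$$\frac12\int\tilde q\,\Big(\log\frac{\tilde q}{l\,l_*}+1\Big)d\sigma .$$
The factors involving $\lambda$ contribute
$$\sum_j\int\big[l_j\log\lambda_j+(F_j-l_j)\log(1-\lambda_j)\big]\ \ge\ \sum_j\int l_j(\log\lambda_j-1).$$
Since $l_j$ is the incoming marginal of $\tilde q$ in window $j$, we obtain
$$\mathcal E\ge h(n^0|f^0)+\frac12\int\Big[\tilde q\log\frac{\tilde q}{FF_*}-\tilde q+f^Jf_*^J\Big]d\sigma-\zeta\log\frac1\kappa-C\kappa .$$
Here $C$ depends only on the total masses of $f(0)$ and $q$.

As $\tau\to0$, both $F$ and $f^J$ converge to $\tilde f^\sharp$ almost everywhere, with a common bound and bounded support. By (6.1) and Fatou's lemma,
$$h(n^0|f^0)+\tfrac12h(\tilde q\,|\,\tilde f\tilde f_*)\le S+C\kappa+2\zeta\log(1/\kappa).$$
As $\zeta\to0$, the triple $(n^0,\tilde f,\tilde q)$ converges to $(f(0),f,q)$ in $L^1$. Apply Fatou's lemma again, and then let $\kappa\to0$. This gives $\mathcal S(f,q)\le S$ and proves Theorem 2.2. ∎

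## 7 Proof of the Lower Bound

Call a path *simple* if, for some $V$:

* $f(0)$ is bounded and vanishes for $|v|>V$;
* $f$ is bounded below by a positive constant on $\{|v|\le V\}$;
* $q$ lies between two positive constants on $\{|v|,|v_*|\le V\}$ and vanishes elsewhere.

By Lemma A.1, it suffices to treat a simple path.

### 7.1 The Profile of a Simple Path

Use $N$ windows of length $\tau=T/N$. Let $g_j$ and $l_j$ be the integrals of $q^+$ and $q^-$ over window $j$, and put $g_0=f(0)$. On $\{|v|\le V\}$ the ratio $\lambda_j=l_j/f^\sharp(t_{j-1})$ is of order $\tau$. Elsewhere set $\lambda_j=0$.

A mark $a=(i,j)$ consists of a birth window $i\ge0$ and a collision window $j>i$. The final marks have $j=\infty$. Let $J_a=[t_{i-1},t_j]$, with $t_{-1}=0$ and $t_\infty=T$. With $\lambda_\infty=1$, put
$$\mathsf P_a=\lambda_j\prod_{i<i'<j}(1-\lambda_{i'}),\qquad n_a=g_i\,\mathsf P_a,\qquad n_a^0=\mathbf 1_{i=0}\,n_a .$$
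For $c$ in window $j$, incoming marks with collision window $j$, and outgoing marks with birth window $j$, put
$$q_{ab}^{a'b'}(c)=q(c)\,\frac{n_a}{l_j}(z)\,\frac{n_b}{l_j}(z_*)\,\mathsf P_{a'}(z')\,\mathsf P_{b'}(z'_*).$$
Since $\sum_in_{(i,j)}=l_j$, this is a profile, and we may take $L=2^N$.

In (5.3), the factors $\mathsf P$ contribute
$$\sum_j\int\big[l_j\log\lambda_j+(f^\sharp(t_{j-1})-l_j)\log(1-\lambda_j)\big]=\sum_j\int l_j(\log\lambda_j-1)+O(\tau).$$
The rest of the collision term is $\frac12\int q\,(\log\frac q{ll_*}+1)\,d\sigma$, and $f^J=f^\sharp+O(\tau)$. Hence
$$\mathcal E=\mathcal S(f,q)+O(\tau).\tag{7.1}$$
We now fix $N$. For every $\eta>0$, the weight $w$ is bounded on $\{s\le1-\eta\}$.

### 7.2 Planting the Collisions

Call a cascade *legal* if its birth and collision times agree with all the marks involved, including those of the targets. The weight $w$ vanishes on all other cascades. Let $\tilde w$ be a continuous function times the indicator of legality, with $0\le\tilde w\le\sup_{s\le1-\eta}w$. Choose it close to $w$ in $L^1(\beta_s\,ds)$ on $\{s\le1-\eta\}$.

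Start from the empty network. For $s\in[0,1-\eta]$, insert each admissible cascade with root $z_0$ at the rate $\mu f^0(z_0)\,\tilde w(s,\gamma)\,dz_0$.

Given the root, *an admissible legal cascade is determined by its shape and marks*. Indeed, two candidate encounters of the same ray would each violate condition 2 for the other. In particular the total rate is at most $C_\eta\mu$.

Let $\mathfrak P$ be the labelled Poisson law times the counting measure on sequences of admissible legal cascades. With respect to $\mathfrak P$, the process has density
$$\Big(\prod\tilde w\Big)\exp\Big(\mu|f^0|-\int(\text{total rate})\,ds\Big).\tag{7.2}$$
On $\{\#Z\le2C_\eta\mu\}$, the law of $Z$ therefore has density at most $e^{C'_\eta\mu}$ with respect to $P$. Choose $C_0>C'_\eta$. This choice does not depend on $\tilde w$ or $\mathcal K$, and it gives $Z\in\mathcal G_\varepsilon$ with probability tending to one.

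Test the empirical measure of labelled cascades against a bounded function. The result differs from its compensator by a martingale of variance $O(1/\mu)$. For a legal cascade, condition 3 can fail only through related targets. By Proposition 4.2, every limit point $\tilde\alpha$ therefore satisfies almost surely
$$\tilde\alpha(ds,d\gamma)=\tilde w\,\beta_{\mathcal K}[\tilde\alpha_{\le s}](d\gamma)\,ds .$$

The right side is the mean of a bounded functional of a Poisson tree. Couple that tree with the tree of the profile, whose lines have bounded intensity. The two trees differ with probability at most $C\|\tilde\alpha_{\le s}-\alpha_{\le s}\|_{TV}$, plus a term that vanishes as $\mathcal K$ exhausts. Fix $\delta>0$. For suitable $\tilde w$ and all large $\mathcal K$, Lemma 5.3 and Gronwall's lemma give
$$\|\tilde\alpha-\mathbf 1_{s\le1-\eta}\,\alpha_s\,ds\|_{TV}\le\delta.\tag{7.3}$$

We now estimate (7.2). The integrated rate is $\mu(|\tilde\alpha|+o(1))$. Bound $\log\tilde w$ above by $\log\max(\tilde w,\kappa)$, and choose first $\kappa$, then $\delta$ and the error in $\tilde w$, small in terms of $\eta$. By (5.5), the density is at most $e^{\mu(\mathcal E+o_\eta(1))}$ with probability tending to one. Here $o_\eta(1)\to0$ as $\eta\to0$.

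We thus obtain sets $\Omega_\varepsilon$ of outcomes such that $Z\in\mathcal G_\varepsilon$, every limit satisfies (7.3), and
$$\mathfrak P(\Omega_\varepsilon)\ge e^{-\mu(\mathcal E+o_\eta(1))}.\tag{7.4}$$

### 7.3 Completing the Network

An open ray with a colliding mark is *pending*. The planted network has at most $C\eta\mu$ pending rays. Their motion after their collision window is not controlled, and a single one could spoil the construction. We give each of them a new partner.

Let $e$ be a ray with collision window $j$. An *option* for $e$ is an encounter of $e$ with a new particle, in window $j$, such that $1\le|v-v_*|\le2$ and $\frac13\le B/|v-v_*|\le\frac23$. We choose options with probability proportional to $B\,dt\,dv_*\,d\omega$. An option creates three new lines. Their velocities relative to $e$ have bounded densities.

An option is *clear* if its new lines have no recollision with $e$ or with each other, and stay at distance greater than $\varepsilon$ from all other rays during $[0,T]$. Two options *conflict* if their new lines come within distance $\varepsilon$ during $[0,T]$.

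**Lemma 7.1 [Completion].** *Given $M$, there are $\eta_0,c_0>0$, independent of $C_0$, with the following property. Consider networks on a typical sequence, with limit ray density at most $M$ and with at most $\eta_0\mu$ pending rays. After removing $o(\mu)$ particles, let $k$ be the number of pending rays. Then independent options for them are all clear and free of conflicts with probability at least $c_0^{\,k}$.*

*Proof.* **Related rays.** By Lemmas 3.1 and 3.2, we may remove $o(\mu)$ particles so that the joint history of any two related rays is a tree. Attach an option to one or both rays. By Lemma 3.1 and Markov's inequality, this creates a recollision with probability $o(1)$, except for a set of histories of measure $o(1)$. We remove those histories by Lemma 3.2. Relatives now contribute only $o(1)$ to the probabilities below.

**Clear options.** Let $\mathsf v(e,R')$ be the probability that the new lines of an option for $e$ avoid all rays of $R'$. Take any sequence of subnetworks $R'$ with a limit density. Apply Proposition 4.2 to a uniformly distributed line $e$ carrying two independent options. Initial overlaps have probability $O(\varepsilon)$.

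In the limit, the two avoidance events are independent given $e$, and each has probability at least $4c_1$, where $c_1=c_1(M)>0$. Computing the first two moments shows that $\mathsf v(\cdot,R')$ converges in $L^2$ to this probability. Hence
$$D(R')=\{e:\ \mathsf v(e,R')<3c_1\}$$
has volume $o(1)$, uniformly in $R'$.

Suppose that an option for a ray $e$ avoids all unrelated rays with probability less than $2c_1$. A blocking ray disappears from $R_e$ with probability at most $Lp$. If $Lp\le c_1/2$, we thus have $e\in D(R_e)$ with probability at least $1/2$. By (3.3), there are only $o(\mu)$ such rays. We remove an ancestor of each. Every remaining option is then clear with probability at least $c_1$.

**Conflicts.** At time $t$, a new line is at $e(t)+(t-t_c)u+O(\varepsilon)$. Here $t_c$ is uniform in a window, and $u$ is independent of it, with bounded density and support. The displacement $(t-t_c)u$ therefore has density at most $C|y|^{1-d}$ on the torus. The same holds for the difference of two such displacements. A conflict keeps two lines within $C\varepsilon$ of each other for a time $\varepsilon$. So options for $e$ and $e'$ conflict with probability at most $\mu^{-1}\Xi(e-e')$, where
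$$\Xi(z)=C\int_0^{T+1}|z(t)|^{1-d}\,dt .$$
This function is integrable on bounded sets and continuous with values in $[0,\infty]$.

Put $c_2=c_1^2/40$, and choose $A$ such that $M\int(\Xi-A)_+<c_2$. For $A'>A$, write
$$\Xi\le A+(\Xi\wedge A'-A)_++(\Xi-A')_+ .$$
We sum over the pending rays $e'$ unrelated to $e$, and divide by $\mu$.

* The first term gives at most $2A\eta_0$, which is at most $c_2$ for small $\eta_0$.
* The second term is bounded and continuous. For small $\varepsilon$ it gives at most $c_2$, uniformly in $e$.
* For the third term, let $D(R')$ be the set where $\mu^{-1}\sum_{e'\in R'}(\Xi-A')_+(\cdot-e')\ge2^{-L-1}c_2$. Its volume tends to zero as $A'\to\infty$. If the third term gives more than $c_2$, then for $p=1/2$ we have $e\in D(R_e)$ with probability at least $2^{-L-1}$.

Let $A'\to\infty$ slowly. By (3.3), removing $o(\mu)$ particles eliminates the rays for which the third term exceeds $c_2$.

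Now condition every option on being clear. For each pending ray, the probabilities of its conflicts sum to at most $1/8$. We use the Lovász local lemma [AS, Lemma 5.1.1]: if events with a dependency graph satisfy $\mathrm{Prob}(E_i)\le x_i\prod_{j\sim i}(1-x_j)$ with $x_i\in[0,1)$, then none of them occurs with probability at least $\prod_i(1-x_i)$. It applies with $x_i=2\,\mathrm{Prob}(E_i)$, and shows that there is no conflict with probability at least $e^{-k}$. Take $c_0=c_1e^{-1}$. ∎

### 7.4 Conclusion

Take any sequence of outcomes in $\Omega_\varepsilon$ and pass to a convergent subsequence. Put $M=2\sup\sum_an_a$. By (7.3), trimming $C\delta\mu$ particles makes the limit ray density at most $M$.

Consider an unplanned encounter of two rays, later than both births and inside both intervals. If the rays are related, their joint history contains a tree diagram with a recollision. If they are unrelated, condition 2 shows that the chain of the ray inserted later lies outside $\mathcal K$ at that time. The two histories and the encounter then form a tree diagram in a set of small measure.

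For large $\mathcal K$, Lemma 3.2 eliminates all these encounters, and all initial overlaps, by removing $\delta\mu$ particles. For small $\eta$ we can then apply Lemma 7.1. Since the sequence was arbitrary, the construction works for every outcome in $\Omega_\varepsilon$ once $\varepsilon$ is small.

Let $Z'$ consist of the remaining particles and the particles of the chosen options. The planned motion obeys the reflection law and has no other contact. Apart from a null set, it is therefore the hard sphere trajectory of $Z'$. Each particle collides at most once per window, so all depths are at most $N$. At most $C\eta\mu$ particles have been removed or added, where $C$ depends only on the profile. By (7.3), for small $\eta$ we have
$$Z'\in E:=\{X^\varepsilon\in\mathcal O\}\cap\mathcal A_\theta ,$$
where $\theta_k$ is a large constant for $k<N$ and is zero for $k\ge N$.

It remains to compare measures. By (3.1) and (H1), the options of a ray have $\mu f^0$-measure bounded below. The particle of a clear option meets only its own ray, so different choices add different sets of particles. By Lemma 7.1, the pairs (outcome, added set) have total weight at least $e^{-C\eta\mu}\,\mathfrak P(\Omega_\varepsilon)$.

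Conversely, such a pair is determined by $Z'$, the labels, and the following data:

* the subset of $Z'$ that was added;
* the removed particles;
* the set of cascades that lost a ray, with their shapes and marks.

Indeed, the shapes and marks of the other cascades can be read from the trajectory of $Z'$. Shapes and marks then determine all the cascades successively.

Each of the three items involves at most $C\eta\mu$ objects. The removed particles have total Poisson weight $\sum_{k\le C\eta\mu}(\mu|f^0|)^k/k!=e^{\mu o_\eta(1)}$. The other two items allow $e^{\mu o_\eta(1)}$ choices. Hence, by (7.4),
$$\mathbb P_\varepsilon(E)\ge P(E)\ge e^{-\mu o_\eta(1)}\,\mathfrak P(\Omega_\varepsilon)\ge e^{-\mu(\mathcal E+o_\eta(1))}.$$
Together with (7.1), this proves Theorem 2.1. ∎

## Appendix A. Approximation by Simple Paths

**Lemma A.1.** *Every path satisfying (H2) is a limit of simple paths $(f_k,q_k)$ with $\limsup\mathcal S(f_k,q_k)\le\mathcal S(f,q)$.*

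*Proof.* We make four successive approximations.

**Smoothing in space.** Convolve $f$ and $q$ in $x$, which gives a path. The term $\int ff_*\,d\sigma$ converges, by the last condition of (H2). Write
$$\int q\log\frac q{ff_*}=2\int q\log\frac qf-\int q\log q .$$
By convexity, convolution does not increase the first integral on the right. The second is lower semicontinuous, since the second moments are fixed. The initial entropy is handled by convexity and (H1).

Put $\Gamma=\int_0^Tq^+dt$. We may now assume that $f(0)+\Gamma\le\Upsilon(v)$, with $\int(1+|v|^2)\Upsilon\,dv<\infty$. Moreover $\Gamma$ has finite entropy, because it is a marginal of $q\sigma$, and $q\sigma$ has finite entropy relative to $e^{-|v|^2-|v_*|^2}\sigma$.

**Truncating the flux.** Set
$$q_k=(q\wedge k)\mathbf 1_{|v|,|v_*|\le k},\qquad f_k(0)=f(0)+\int_0^T(q^+-q_k^+)\,dt .$$
Then $f_k\downarrow f$ and $f_k\le\Upsilon$. Also $q_k\log\frac{q_k}{f_kf_{k*}}\le q_k\log\frac q{ff_*}$. Dominated convergence gives the bound on the action.

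**Truncating the density.** Now $q$ is bounded with bounded support. Replace $f(0)$ by $(f(0)\wedge V)\mathbf 1_{|v|\le V}$. For large $V$, the new density is at least $1$ on every modified line that takes part in collisions. So we still have a path, and the action converges by dominated convergence.

**Adding a background.** Add $\kappa\mathbf 1_{|v|\le V}$ to $f(0)$ and $\kappa^2\mathbf 1_{|v|,|v_*|\le V}$ to $q$. For small $\kappa$, the new density $\hat f$ satisfies $\hat f\ge f+\frac\kappa2\mathbf 1_{|v|\le V}$, and the new path is simple. By subadditivity of $h$, the dynamical action increases by at most
$$\tfrac12\,h\big(\kappa^2\mathbf 1_{|v|,|v_*|\le V}\ \big|\ \hat f\hat f_*-ff_*\big)=O(\kappa).$$
The initial entropy converges as well. ∎
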